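\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thmA}{Theorem \ref{Filling}}
\newtheorem*{thmB}{Theorem \ref{NoMetric}}
\newtheorem*{thmC}{Theorem \ref{Slopes}}

\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\cO{{\mathcal O}}
\def\cD{{\mathcal D}}
\def\sd{\operatorname{sd}}
\def\vol{\operatorname{vol}}

\begin{document}

\title{Median spaces and Dehn filling: hyperbolic 3-manifolds have unbounded cubical dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that for every $r$ there is a closed hyperbolic 3-manifold whose fundamental group acts freely on no CAT(0) cube complex of dimension at most $r$, and on no complete connected median metric space of rank at most $r$. For the $p/q$ Dehn filling of any one-cusped hyperbolic 3-manifold, the rank required is at least a constant times $(\log\max(|p|,|q|))^{1/3}$. This follows from an extension of Hatcher's finiteness theorem for boundary slopes from trees to all median spaces of finite rank. We also deduce that the metrization theorem of Bestvina, Bromberg and Sageev has no equivariant version, already for hyperbolic groups acting on $\R^3$.
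\end{abstract}

The fundamental group of a closed hyperbolic 3-manifold acts freely and cocompactly on a CAT(0) cube complex \cite{KM,BW}. This action is the starting point of Agol's proof of the virtual Haken conjecture \cite{Ag}, but its construction gives no control on the dimension. The best one could hope for is a median geometry on the universal cover itself. Bestvina, Bromberg and Sageev \cite{BBS} proved that a topological median algebra structure on $\R^n$, or on an ER homology manifold, is locally a CAT(0) cube complex, and that it comes from a complete median metric exactly when its intervals are compact. The question we consider is which of these geometries are available to a group. Does every closed hyperbolic 3-manifold group act freely on a median metric space of rank 3, or at least of some universal rank? We show that it does not.

\begin{thmA}
Let $M$ be an orientable one-cusped hyperbolic 3-manifold of finite volume, with a fixed basis of its peripheral subgroup. There is $c>0$ with the following property. If the Dehn filling $M(p/q)$ is hyperbolic, and its fundamental group acts freely on a CAT(0) cube complex of dimension $r$ or on a complete connected median metric space of rank $r$, then
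$$r\geq c\,\big(\log\max(|p|,|q|)\big)^{1/3}.$$
\end{thmA}

No cocompactness or local finiteness is assumed. For example, the $1/q$ surgeries on the figure-eight knot, $q\ge2$, are hyperbolic homology spheres of volume less than $2.03$ for which the necessary dimension tends to infinity.

The obstruction is a metric one, and it does not apply to topological median algebras. We use this difference to show that the metrization theorem of \cite{BBS} cannot be made equivariant, even if one is allowed to change the median and to raise the dimension.

\begin{thmB}
For every $r$ there is a closed hyperbolic 3-manifold $N$ with the following two properties. The universal cover $\R^3$ has a $\pi_1N$-invariant topological median algebra structure which is completely metrizable. The group $\pi_1N$ has no free isometric action on a complete connected median metric space of covering dimension at most $r$.
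\end{thmB}

Both results come from a theorem about arbitrary groups. Two commuting elements $\mu,\lambda$ of a group $\Gamma$ define a map from the torus to $B\Gamma$. We write $\mu\wedge\lambda\in H_2(\Gamma;\Q)$ for the image of the fundamental class.

\begin{thmC}
Suppose that $\mu\wedge\lambda=0$. There is $C=C(\Gamma,\mu,\lambda)$ with the following property. Let $\Gamma$ act on a complete connected median metric space of rank at most $r$, and let $p,q$ be coprime integers. If $\mu^p\lambda^q$ fixes a point and $\langle\mu,\lambda\rangle$ does not, then $\max(|p|,|q|)\leq e^{Cr^3}$.
\end{thmC}

For a 3-manifold group acting on simplicial trees, the finiteness here is Hatcher's theorem that a boundary torus carries finitely many boundary slopes \cite{Ha}. The closest earlier result in higher dimension is due to Li \cite{Li}. For manifolds with no closed nonperipheral incompressible surface, he showed that immersed surfaces with the 4-plane property realize finitely many slopes, and that only finitely many fillings are homeomorphic to nonpositively curved cube complexes. We remove the hypothesis on closed surfaces, and we replace 4 by any number (Corollary \ref{Planes}). Torsion-free cubulated hyperbolic groups which need large dimension were found among small cancellation groups by Jankiewicz \cite{Ja} and among random groups by Munro \cite{Mu}. To our knowledge, no such family of hyperbolic 3-manifolds was known.

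Hatcher's proof shows that certain linear spaces are isotropic for a 2-form. For representations into $SL_n$ there is a similar form, written in the coordinates of Fock and Goncharov \cite{FG}; see \cite{NZ,GTZ,DGG} for its behavior on tetrahedra. Tropical versions of these coordinates are defined on affine buildings \cite{Ka,Le}. Our main construction defines such coordinates on any median space of finite rank. They record how much of a set of halfspaces can be covered by a given number of nested families, as in Greene--Kleitman theory \cite{Gr}. To prove that they obey the same relations as in a building, we adapt the generic nilpotent matrices of Gansner \cite{Ga} and Saks \cite{Sk}.

The paper is organized as follows. Sections \ref{Prelim} and \ref{Buildings} contain background on median spaces and on buildings. Section \ref{RankOne} gives Hatcher's argument for trees, in a form which serves as a model for the rest. In Section \ref{Labelled} we set up the linear algebra, and in Section \ref{Posets} we relate posets to buildings. Theorem \ref{Slopes} is proved in Section \ref{HigherRank} and applied in Section \ref{Applications}.

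Throughout, \emph{median space} means median metric space, and actions on metric spaces are by isometries. A finite dimensional CAT(0) cube complex with its $\ell_1$ metric is a complete connected median space whose rank is its dimension.

\section{Median algebra preliminaries}\label{Prelim}

\subsection{Halfspaces and weights}

The \emph{width} of a poset is the largest size of an antichain. By Dilworth's theorem, a finite poset of width $w$ is a union of $w$ chains. A \emph{filter} is an upward closed subset. A poset is \emph{weighted} if each element $h$ has a weight $\nu(h)>0$. The weight of a finite subset is the sum of the weights of its elements.

Let $(X,d)$ be a median space of rank at most $r$, with median $xyz$ and intervals $[x,y]$. We use the following standard facts \cite{Bo2}. A finite subset generates a finite subalgebra. The gate map $z\mapsto xyz$ is a homomorphism retracting $X$ onto $[x,y]$. Call a subalgebra $A$ \emph{discrete} if its intervals are finite. It is then the vertex set of a CAT(0) cube complex of dimension at most $r$. The edges dual to a halfspace $h$ of $A$ all have the same length $\nu(h)$. Thus the halfspaces of $A$, ordered by inclusion, form a weighted poset. For $x,y\in A$, the halfspaces which contain $x$ and not $y$ have total weight $d(x,y)$.

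\begin{lemma}\label{Trace}
Let $A\subset A'$ be discrete subalgebras and let $x,y\in A$.
\begin{enumerate}
\item The halfspaces of $A$ containing $x$ and not $y$ form a poset of width at most $r$.
\item If $h$ is a halfspace of $A$, the halfspaces $h'$ of $A'$ with $h'\cap A=h$ have total weight $\nu(h)$.
\item The halfspaces of $A$ containing exactly one of $x,y$ are identified, as a weighted poset, with the halfspaces of $A\cap[x,y]$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (1), two incomparable halfspaces cross. For (2), choose an edge of $A$ from $x'\in h$ to $y'\notin h$. Then $h'\cap A=h$ if and only if $h'$ contains $x'$ and not $y'$. In (3), the identification is intersection with $[x,y]$, and its inverse is preimage under the gate map.
\end{proof}

\subsection{Isometries}

We need two results. Bowditch \cite{Bo1} proved that a complete connected median space of finite rank has a canonical bi-Lipschitz equivalent CAT(0) metric. In particular, this metric is preserved by isometries. Fioravanti \cite[Corollary A]{Fi} proved that an isometry of a connected median space of finite rank either fixes a point or translates along an invariant geodesic line.

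\begin{lemma}\label{Axis}
Let $s,g$ be commuting isometries of a complete connected median space of finite rank. Suppose that $s$ fixes a point and $\langle s,g\rangle$ does not. Then there are a point $x$ and $\tau>0$ with $sx=x$ and $d(x,g^jx)=j\tau$ for all $j\geq0$.
\end{lemma}

\begin{proof}
The fixed set of $s$ is a $g$-invariant subalgebra. It is convex in the CAT(0) metric, hence connected. Apply Fioravanti's theorem to the action of $g$ on it.
\end{proof}

\section{Norms, lattices, buildings}\label{Buildings}

Let $\Bbbk$ be a field, $\cO=\Bbbk[[t]]$ and $K=\Bbbk((t))$, with the $t$-adic absolute value normalized by $\log|t|=-1$. Let $W$ be an $n$-dimensional vector space over $K$ with a fixed determinant form. By a \emph{norm} on $W$ we mean a function
$$y\Big(\sum z_if_i\Big)=\max_i|z_i|e^{-s_i},$$
where $(f_i)$ is a basis and $s\in\R^n$. We say that the basis \emph{splits} $y$, with coordinates $s$. A lattice $\bigoplus\cO f_i$ is identified with the norm having coordinates $0$. For norms $y_1,\dots,y_n$ put
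$$\delta(y_1,\dots,y_n)=\sup_{v_i\neq0}\ \log\frac{|\det(v_1,\dots,v_n)|}{y_1(v_1)\cdots y_n(v_n)},\qquad \vol(y)=\delta(y,\dots,y).$$
The function $\delta$ is symmetric. By multilinearity and the ultrametric inequality, the supremum is attained with each $v_i$ in a given splitting basis of $y_i$. For lattices $L_i$, it is the maximum of $\log|\det(v_1,\dots,v_n)|$ over $v_i\in L_i$.

We recall the following facts about the set $Y$ of norms \cite{Pa}. Any two norms are split by a common basis. The Euclidean distance between their coordinates defines a CAT(0) metric on $Y$. Each level set of $\vol$ is a convex copy of the Bruhat--Tits building of $PGL_n(K)$, which is a simplicial complex with finitely many shapes of cells.

A \emph{semilinear map} will be a bijection of $W$ which is semilinear for an automorphism of $K$ preserving the absolute value. It acts isometrically on $Y$ and changes $\delta$ by an additive constant. If it preserves $\vol$, it acts simplicially on each level set.

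\begin{lemma}\label{Ptolemy}
Let $S$ be a list of $n-2$ norms, let $y_0,\dots,y_3$ be norms, and put $c_{ij}=\delta(S,y_i,y_j)$. Then two of the numbers $c_{01}+c_{23}$, $c_{02}+c_{13}$, $c_{03}+c_{12}$ are equal.
\end{lemma}

\begin{proof}
To each of these $n+2$ norms, counted with repetition, assign the vector $\sum Z_if_i$. Here $(f_i)$ is a splitting basis, with coordinates $s$, and the $Z_i$ are new indeterminates. Give the ring of polynomials in all the indeterminates the Gauss absolute value with $|Z_i|=e^{s_i}$. It is multiplicative and ultrametric, and $\log|\det|$ of any $n$ of the vectors is $\delta$ of the corresponding norms. The three-term Pl\"ucker relation now shows that the largest of the three numbers occurs at least twice.
\end{proof}

Let $\R^n_0\subset\R^n$ be the subspace of vectors with coordinate sum zero. For $\tau>0$ put
$$\Lambda(\tau)=\{\ell\in\R^n_0 : 2\tau/\sqrt n\leq\|\ell\|_2\leq2\tau\}.$$

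\begin{lemma}\label{BuildingAxis}
Let $g$ be semilinear, $L$ a lattice and $\tau>0$. Suppose that $L\cap g^jL$ has colength $j\tau$ in both $L$ and $g^jL$, for all $j\geq0$. Then for each integer $J\geq1$ there are a norm $y$ and $\ell\in\Lambda(\tau)$ such that
$$\delta(g^{j_1}y,\dots,g^{j_n}y)=\vol(y)+\sum_i j_i\ell_i\quad\text{whenever } J\geq j_1\geq\dots\geq j_n\geq0.$$
\end{lemma}

\begin{proof}
In a common splitting basis, the coordinates of $L$ and $g^jL$ differ by a vector with sum $0$ and $\ell_1$-norm $2j\tau$. So $g$ preserves $\vol$, and its translation length lies between $2\tau/\sqrt n$ and $2\tau$. A cellular isometry of a complex with finitely many shapes attains its minimal displacement \cite{Br}. Hence $g$ has an axis in a level set of $\vol$ \cite[II.6.8]{BH}.

Take $y$ on the axis, and a basis splitting $y$ and $g^Jy$. By uniqueness of geodesics, this basis splits $g^jy$ for $0\leq j\leq J$, with coordinates $s+j\ell$ for some $\ell\in\Lambda(\tau)$. Order the basis so that $\ell_1\geq\dots\geq\ell_n$. The left side of the formula is $\vol(y)$ plus the maximum of $\sum j_i\ell_{\pi(i)}$ over permutations $\pi$. This maximum is attained at the identity.
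\end{proof}

\section{Median spaces of rank one}\label{RankOne}

In this section we explain the finiteness of slopes for trees. Only the notation and Lemma \ref{Identity} are needed later. For linear functionals $x,y,z$ on a real vector space, define the 2-form
$$\vartheta(x,y,z)=x\wedge y+y\wedge z+z\wedge x=(x-z)\wedge(y-z).$$
It is invariant under cyclic permutation, and it vanishes on any subspace on which two of its arguments agree.

\begin{lemma}\label{Identity}
Let $c_{ij}$, $0\leq i<j\leq3$, and $u_0,\dots,u_3$ be linear functionals. For each $i$, let $j<k<l$ be the other three indices. Then
\begin{align*}
\sum_i(-1)^i\vartheta(c_{jk},c_{kl},c_{jl})&=\vartheta(c_{01}+c_{23},\,c_{02}+c_{13},\,c_{03}+c_{12}),\\
\sum_i(-1)^i\vartheta(u_j,u_k,u_l)&=0.
\end{align*}
\end{lemma}

\begin{proof}
Both sides of the first identity expand into the same twelve terms, one for each pair of adjacent edges of the tetrahedron. In the second, each $u_j\wedge u_k$ occurs twice, with opposite signs.
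\end{proof}

Let $M$ be a compact oriented 3-manifold with torus boundary. Suppose that it is triangulated with one vertex, so that the boundary consists of two triangles with edges $\mu,\lambda,\mu\lambda$. An action of $\pi_1M$ on a tree with a basepoint gives each edge a length. On each tetrahedron, two of the three sums of opposite edge lengths agree. So the vector of lengths lies in one of finitely many linear subspaces, obtained by choosing one such equation for each tetrahedron.

Now sum the first identity over all tetrahedra. The interior triangles cancel. If the boundary edges have lengths $a,b,a+b$, what remains is, up to sign,
$$\vartheta(a,b,a+b)-\vartheta(b,a,a+b)=-2\,a\wedge b.$$
This form must vanish, so each subspace allows at most one ratio $a:b$. This applies when the basepoint lies on a line along which $\mu$ and $\lambda$ translate by $a,b>0$.

In higher rank the four-point condition fails, already for the corners of a rectangle with unequal sides. We will replace the six edge lengths by a larger set of coordinates.

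\section{Labelled simplices}\label{Labelled}

\subsection{Definitions}

Fix $n\geq3$. Let $\Delta_k^m$ be the set of $\alpha=(\alpha_0,\dots,\alpha_k)\in\Z_{\geq0}^{k+1}$ with sum $m$, and let $\epsilon_i$ be the standard basis vectors. A \emph{labelled $k$-simplex} is a function $c:\Delta_k^n\to\R$ with $c(n\epsilon_i)=0$ for all $i$. Its face $\partial_ic$ is its restriction to $\{\alpha_i=0\}$. Any function $c$ on $\Delta_k^n$ can be \emph{normalized} to a labelled simplex by subtracting $\sum_i\alpha_ic(n\epsilon_i)/n$. Normalization commutes with taking faces, and it sends constants to zero.

For $\alpha\in\Delta_k^{n-2}$ write $c^\alpha_{ij}=c(\alpha+\epsilon_i+\epsilon_j)$. A labelled tetrahedron is \emph{admissible} if, for each $\alpha\in\Delta_3^{n-2}$, two of the numbers
\begin{equation}\label{three}
c^\alpha_{01}+c^\alpha_{23},\qquad c^\alpha_{02}+c^\alpha_{13},\qquad c^\alpha_{03}+c^\alpha_{12}
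\end{equation}
are equal. This is a closed condition, unaffected by scaling or normalization.

Let $\cD_k$ be the free abelian group on the labelled $k$-simplices for $k\leq2$, and on the admissible tetrahedra for $k=3$. With $\partial=\sum(-1)^i\partial_i$, this is a chain complex. An element of $\cD_2$ \emph{bounds $N$ tetrahedra} if it is the boundary of a signed sum of at most $N$ admissible tetrahedra.

Norms $y_0,\dots,y_k$ determine a labelled simplex $[y_0,\dots,y_k]$. It is the normalization of the function which sends $\alpha$ to the value of $\delta$ on the list with $\alpha_i$ copies of $y_i$. This construction commutes with faces and is invariant under semilinear maps. By Lemma \ref{Ptolemy}, its tetrahedra are admissible.

For $u,v\in\R_0^n$, let $U_k=u_1+\dots+u_k$ and $V_k=v_1+\dots+v_k$. Define a labelled triangle and an element of $\cD_2$ by
$$c_{u,v}(\alpha)=U_{\alpha_1+\alpha_2}+V_{\alpha_2},\qquad T(u,v)=(c_{u,v})-(c_{v,u}).$$
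In the situation of Lemma \ref{BuildingAxis}, for positive integers $a,b$ with $a+b\leq J$, we have
\begin{equation}\label{standard}
[y,g^ay,g^{a+b}y]-[y,g^by,g^{a+b}y]=T(a\ell,b\ell).
\end{equation}

\subsection{The 2-form}

The labelled triangles form a vector space, on which the $c^\alpha_{ij}$ are linear functionals. Following \cite{FG}, consider the 2-form
$$\omega=\sum_{\alpha\in\Delta_2^{n-2}}\vartheta(c^\alpha_{01},c^\alpha_{12},c^\alpha_{02}).$$
If a labelled triangle $c$ depends linearly on some parameters, we write $\omega(c)$ for the pullback of $\omega$ to the parameter space.

\begin{lemma}\label{Cocycle}
For each $\alpha\in\Delta_3^{n-2}$, choose two of the expressions \eqref{three}. On the space of labelled tetrahedra for which the chosen expressions agree, $\sum_i(-1)^i\omega(\partial_ic)=0$.
\end{lemma}

\begin{proof}
Put $\theta_i(\alpha)=\vartheta(c^\alpha_{jk},c^\alpha_{kl},c^\alpha_{jl})$, where $j<k<l$ are the indices other than $i$. By Lemma \ref{Identity}, $\sum_i(-1)^i\theta_i(\alpha)=0$ for each $\alpha$. Sum over $\alpha$. The terms with $\alpha_i=0$ add up to $\sum(-1)^i\omega(\partial_ic)$.

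The other terms have $\alpha=\beta+\epsilon_i$ with $\beta\in\Delta_3^{n-3}$. Fix $\beta$ and put $u_m=c(\beta+(1,1,1,1)-\epsilon_m)$. Then $\theta_i(\beta+\epsilon_i)=\vartheta(u_l,u_j,u_k)$. These four terms cancel by the second identity of Lemma \ref{Identity}.
\end{proof}

\begin{lemma}\label{Torus}
On $\R_0^n\oplus\R_0^n$ we have $\omega(c_{u,v})-\omega(c_{v,u})=-\sum_k u_k\wedge v_k$.
\end{lemma}

\begin{proof}
For $\alpha\in\Delta_2^{n-2}$ put $i=\alpha_1+\alpha_2$ and $j=\alpha_2$, so that $0\leq j\leq i\leq n-2$. For $c=c_{u,v}$,
$$c^\alpha_{01}=U_{i+1}+V_j,\qquad c^\alpha_{12}=U_{i+2}+V_{j+1},\qquad c^\alpha_{02}=U_{i+1}+V_{j+1}.$$
So $\alpha$ contributes $u_{i+2}\wedge v_{j+1}$, and $\omega(c_{u,v})=\sum_{k>m}u_k\wedge v_m$. The difference in the statement is therefore $\sum_{k\neq m}u_k\wedge v_m$. Now use $\sum u_k=0$.
\end{proof}

\subsection{Bounding the slope}

A signed sum of triangles is the boundary of a signed sum of tetrahedra exactly when the terms of the difference cancel in pairs. A \emph{pattern} records the number of tetrahedra, their signs, such a pairing, and a choice as in Lemma \ref{Cocycle} for each tetrahedron. It defines a homogeneous linear system: paired triangles agree, and the chosen expressions agree. There are finitely many patterns of a given size, and a projection of a linear subspace is a linear subspace. This gives the following.

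\begin{lemma}\label{Closed}
Fix $N$ and signs $\eta_1,\dots,\eta_m$. The set of tuples of labelled triangles $(c_1,\dots,c_m)$ for which $\sum\eta_i(c_i)$ bounds $N$ tetrahedra is a finite union of linear subspaces. In particular, it is closed and invariant under scaling. \qed
\end{lemma}

\begin{prop}\label{Height}
Let $a,b$ be coprime positive integers, let $0\neq\ell\in\R_0^n$, and let $m,N\geq1$. If $mT(a\ell,b\ell)$ bounds $N$ tetrahedra, then $\max(a,b)\leq4^{Nn^3}$.
\end{prop}

\begin{proof}
Choose a pattern for the given tetrahedra, and use it with $mT(u,v)$ for unknown $u,v\in\R^n_0$. This is a linear system in the labels of the tetrahedra and in $U_k,V_k$, $0<k<n$. There are at most $N\binom{n+3}3+2(n-1)\leq Nn^3$ unknowns. Each equation has integer coefficients whose absolute values sum to at most 4. By Lemmas \ref{Cocycle} and \ref{Torus}, the form $\sum u_k\wedge v_k$ vanishes on the solution space. That is,
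\begin{equation}\label{isotropic}
\langle u,v'\rangle=\langle u',v\rangle\quad\text{for any two solutions.}
\end{equation}

Add the equations $V_k=\zeta U_k$, with a real parameter $\zeta$, and let $R(\zeta)$ be the matrix of the enlarged system. Let $S_\zeta\subset\R^n_0$ be the space of vectors $u$ which occur in its solutions. The solutions with $u=0$ do not depend on $\zeta$, so $\operatorname{rank}R(\zeta)+\dim S_\zeta$ is constant. By \eqref{isotropic}, the spaces $S_\zeta$ are pairwise orthogonal, so all but finitely many are zero. On the other hand, $a\ell\in S_{b/a}$.

Hence the rank of $R(\zeta)$ drops at $b/a$, and $b/a$ is a root of a nonzero minor $f\in\Z[\zeta]$. This minor has at most $Nn^3$ rows, so its coefficients have absolute value at most $4^{Nn^3}$. Finally, $a$ divides the leading coefficient of $f$, and $b$ divides its lowest nonzero coefficient.
\end{proof}

\section{From posets to buildings}\label{Posets}

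\subsection{Finite posets}

Let $F_0\supset\dots\supset F_k$ be filters in a weighted poset, with $F_0\setminus F_k$ finite and of width at most $n$. For $\alpha\in\Delta_k^n$, let $\kappa(\alpha)$ be the largest weight of a union of $n$ chains, where $\alpha_i$ of the chains are chosen in $F_i\setminus F_k$. The chains may overlap or be empty. We write $[F_0,\dots,F_k]$ for the normalization of $\kappa$. Our aim is to realize this labelled simplex by lattices.

Let $P$ be a finite poset. Let $\Bbbk$ be a field containing elements $\xi_{hh'}$, one for each pair $h<h'$, which are algebraically independent over $\Q$. Let $E(P)$ be the $\Bbbk$-vector space with basis $(e_h)_{h\in P}$. We make it an $\cO$-module of length $|P|$ by letting $t$ act as the nilpotent map
\begin{equation}\label{action}
\Xi e_h=\sum_{h'>h}\xi_{hh'}e_{h'}.
\end{equation}
If $F$ is a filter, then $E(F)$ is a submodule, with quotient $E(P\setminus F)$. The next lemma is a version, for several filters, of the theorem of Gansner and Saks.

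\begin{lemma}\label{Generic}
Let $G_1,\dots,G_m$ be filters in $P$. The largest length of a submodule $\langle x_1,\dots,x_m\rangle$ with $x_j\in E(G_j)$ equals the largest size of a union of chains $C_j\subset G_j$.
\end{lemma}

\begin{proof}
The quotient $E(P)/\langle x_1,\dots,x_m\rangle$ is presented over $\cO$ by the matrix $(t-\Xi\mid x_1\cdots x_m)$, whose rows are indexed by $P$. Its length is the least valuation of a maximal minor.

A nonzero term of such a minor assigns distinct columns to the rows. Row $h$ is assigned column $h$, or a column $h'<h$, or a column $x_j$ with $h\in G_j$. Let $S$ be the set of rows of the last two kinds. If $h\in S$ is assigned a column $h'\in P$, then $h'\in S$, since its own column is taken. Hence $S$ is a disjoint union of chains, whose least elements are assigned distinct columns $x_j$. The chain ending at $x_j$ lies in $G_j$. The term has valuation $|P|-|S|$, and this gives one inequality.

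Conversely, take chains $C_j\subset G_j$, which we may assume disjoint, with union $S$. Put $x_j=e_{\min C_j}$, or $x_j=0$ if $C_j$ is empty. The chains define a term as above. No other term of the same minor involves the same monomial in the $\xi_{hh'}$. Indeed, each column $x_j$ has at most one nonzero entry, and the remaining rows must use the diagonal. So this minor has valuation at most $|P|-|S|$.
\end{proof}

In particular, by Dilworth's theorem, the least number of generators of $E(P)$ is the width of $P$.

\begin{lemma}\label{Lattices}
Let $F_0\supset\dots\supset F_k$ be as above, with all weights equal to 1. Let $L_0\subset W$ be a lattice and $\pi:L_0\to E(F_0\setminus F_k)$ a surjection of $\cO$-modules. Put $L_i=\pi^{-1}E(F_i\setminus F_k)$. Then $[F_0,\dots,F_k]=[L_0,\dots,L_k]$.
\end{lemma}

\begin{proof}
Fix $\alpha$, and let $i_1,\dots,i_n$ be a list containing each $i$ exactly $\alpha_i$ times. Then $\vol(L_0)-\delta(L_{i_1},\dots,L_{i_n})$ is the least colength in $L_0$ of a submodule $\langle v_1,\dots,v_n\rangle$ with $v_j\in L_{i_j}$. It suffices to show that this colength is $|F_0\setminus F_k|-\kappa(\alpha)$.

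Applying $\pi$ and Lemma \ref{Generic} shows that it is at least this number. The same lemma gives $v_j\in L_{i_j}$ for which the lattice $\langle v_1,\dots,v_n\rangle+\ker\pi$ has exactly this colength. By Nakayama's lemma, that lattice has a basis consisting of some of the $v_j$ and some elements of $\ker\pi$. Since $\ker\pi$ lies in every $L_i$, we can put the latter in place of the unused $v_j$.
\end{proof}

\begin{cor}\label{Faces}
For arbitrary weights, the face $\partial_i[F_0,\dots,F_k]$ is obtained by omitting $F_i$, and $[F_0,F_1,F_2,F_3]$ is admissible.
\end{cor}

\begin{proof}
If all weights are 1, then $\pi$ exists because the width is at most $n$, and Lemma \ref{Lattices} applies. If the weights are integers, replace each element $h$ by a chain of $\nu(h)$ elements of weight 1, each related to the rest of the poset as $h$ was. This does not change $\kappa$. The general case follows by scaling and continuity.
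\end{proof}

\subsection{Periodic posets}

For a set $Z$, let $C_k(Z)$ be the free abelian group on $Z^{k+1}$, with the usual boundary. Barycentric subdivision is the chain map
$$\sd(z_0,\dots,z_k)=\sum_{\pi}\operatorname{sgn}(\pi)\,\big(\{z_{\pi(0)}\},\{z_{\pi(0)},z_{\pi(1)}\},\dots,\{z_0,\dots,z_k\}\big),$$
where $\pi$ runs over the permutations of $\{0,\dots,k\}$. Its terms are increasing sequences of finite subsets of $Z$.

The following definition describes the halfspaces along an axis. A \emph{periodic poset of period $\tau>0$} is a weighted poset $Q=Q^+\sqcup Q^-$ of width at most $n$, with an automorphism $g$ preserving $Q^\pm$ and the weights, and with filters $F_j=g^jF_0$, $j\in\Z$, such that:
\begin{itemize}
\item no element of $Q^+$ is comparable with an element of $Q^-$;
\item the set $\{j:h\in F_j\}$ has the form $[j_0,\infty)$ for $h\in Q^+$, and $(-\infty,j_0]$ for $h\in Q^-$;
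\item the sets $F_1\setminus F_0$ and $F_0\setminus F_1$ are finite, and each has weight $\tau$.
\end{itemize}
For a finite nonempty $\sigma\subset\Z$, put $F_\sigma=\bigcap_{j\in\sigma}F_j$. Let $\Phi_Q:C_k(\Z)\to\cD_k$ be $\sd$ followed by $(\sigma_0,\dots,\sigma_k)\mapsto[F_{\sigma_0},\dots,F_{\sigma_k}]$. For positive integers $a,b$ put
$$z_{a,b}=(0,a,a+b)-(0,b,a+b)\in C_2(\Z).$$
The number of tetrahedra in the next proposition is independent of $Q$, $a$ and $b$, and this is what we will need.

\begin{prop}\label{Periodic}
There is $\ell\in\Lambda(\tau)$ such that $\Phi_Q(z_{a,b})-T(a\ell,b\ell)$ bounds $44$ tetrahedra.
\end{prop}

\begin{proof}
There are finitely many $g$-orbits in $Q$. So the weights can be approximated by rational weights for which $Q$ is still periodic, with period close to $\tau$. By Lemma \ref{Closed} and compactness, it suffices to treat rational weights. After scaling and replacing elements by chains, we may assume that all weights are 1. We first realize the filters $F_\sigma$ by lattices, equivariantly.

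Let $\Bbbk=\Q(\xi_{hh'}:h<h'\text{ in }Q)$. Let $g$ act on $K$ coefficientwise, by $\xi_{hh'}\mapsto\xi_{gh,gh'}$. Fix $\sigma$. For large $j$ put $E_j=E(F_\sigma\setminus F_{\{-j,\dots,j\}})$, and let
$$\widehat E_\sigma=\varprojlim_j E_j=\prod_{h\in F_\sigma}\Bbbk e_h.$$
This is an $\cO$-module, on which $t$ acts by \eqref{action}.

We claim that $\widehat E_\sigma$ is free of rank $w$, the width of $Q$. Translate a largest antichain of $Q^+$ by large negative powers of $g$, and a largest antichain of $Q^-$ by large positive powers. This shows that $F_\sigma$ contains infinitely many disjoint antichains of size $w$. A union of $w-1$ chains misses a point of each. By Lemma \ref{Generic}, $E_j$ is generated by $w$ elements, while the least colength of a submodule with $w-1$ generators tends to infinity. So $E_j$ is a sum of $w$ cyclic modules, whose lengths all tend to infinity. For large $j$, the map $E_{j+1}/tE_{j+1}\to E_j/tE_j$ is therefore an isomorphism, and lifting generators gives compatible surjections $\cO^w\to E_j$. Each kernel contains some $t^m\cO^w$, and each $t^m\cO^w$ contains some kernel. Hence $\widehat E_\sigma\cong\cO^w$, as claimed.

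Put $L_\sigma=\widehat E_\sigma\oplus\cO^{n-w}$. If $\sigma\subset\sigma'$, then $L_{\sigma'}\subset L_\sigma$, with quotient $E(F_\sigma\setminus F_{\sigma'})$. So the $L_\sigma$ are lattices in a single $n$-dimensional space $W$. By Lemma \ref{Lattices},
$$[F_{\sigma_0},\dots,F_{\sigma_k}]=[L_{\sigma_0},\dots,L_{\sigma_k}]\quad\text{for }\sigma_0\subset\dots\subset\sigma_k.$$
The rule $\sum z_he_h\mapsto\sum g(z_h)e_{gh}$ commutes with \eqref{action}. Together with the coordinatewise action on $\cO^{n-w}$, it defines a semilinear map $g$ of $W$, with $gL_\sigma=L_{\sigma+1}$.

Each $\widehat E_\sigma$ splits into summands for $Q^+$ and $Q^-$. In passing from $L_{\{0\}}$ to $L_{\{j\}}$, the first summand grows by length $j\tau$ and the second shrinks by length $j\tau$. So Lemma \ref{BuildingAxis} applies, with $J=a+b$. Let $y$ and $\ell$ be given by that lemma.

We now have two equivariant chain maps $C_*(\Z)\to C_*(Y)$. The first, $\Psi_0$, is $\sd$ followed by $\sigma\mapsto L_\sigma$. The second, $\Psi_1$, is induced by $j\mapsto g^jy$. Define $H(j)=(g^jy,L_{\{j\}})$ and, inductively for $\rho=(j_0,\dots,j_k)$,
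$$H\rho=g^{j_0}y*(\Psi_0\rho-\Psi_1\rho-H\partial\rho),$$
where $*$ inserts a first vertex. Then $H$ is equivariant and $\partial H+H\partial=\Psi_0-\Psi_1$. It sends a vertex to 1 simplex, an edge to at most $2+1+2=5$, and a triangle to at most $6+1+15=22$.

Pass to labelled simplices. The terms of $\partial z_{a,b}$ cancel up to translation, so $H\partial z_{a,b}$ becomes zero. The chain $\Psi_0z_{a,b}$ becomes $\Phi_Q(z_{a,b})$, and $\Psi_1z_{a,b}$ becomes $T(a\ell,b\ell)$ by \eqref{standard}. Their difference is the boundary of the image of $Hz_{a,b}$, which has at most 44 terms.
\end{proof}

\section{The slope theorem in higher rank}\label{HigherRank}

\begin{thm}\label{Slopes}
Let $\mu,\lambda$ be commuting elements of a group $\Gamma$, with $\mu\wedge\lambda=0$ in $H_2(\Gamma;\Q)$. There is $C$ with the following property. Let $\Gamma$ act on a complete connected median space $X$ of rank at most $r$, and let $p,q$ be coprime. If $\mu^p\lambda^q$ fixes a point and $\langle\mu,\lambda\rangle$ does not, then $\max(|p|,|q|)\leq e^{Cr^3}$.
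\end{thm}

\begin{proof}
We may assume that $pq\neq0$. Put $n=3r$.

\paragraph{Step 1.} We construct a chain map $\Phi:C_k(X)\to\cD_k$, $k\leq3$, which is invariant under all isometries of $X$.

Let $\sigma_0\subset\dots\subset\sigma_k$ be nonempty subsets of $X$, with $|\sigma_k|\leq4$. Let $A\supset\sigma_k$ be a finite subalgebra, and let $F_i$ be the filter of halfspaces of $A$ which contain $\sigma_i$. An element of $F_0\setminus F_k$ contains a given point of $\sigma_0$ and misses one of at most three other points. So $F_0\setminus F_k$ has width at most $3r$, by Lemma \ref{Trace}(1). Let $\kappa_A$ be the function $\kappa$ of these filters.

If $A\subset A'$, then intersection with $A$ sends chains in the sets $F_i\setminus F_k$ for $A'$ to chains in the corresponding sets for $A$. By Lemma \ref{Trace}(2), it does not decrease the weight of their union. Hence $0\leq\kappa_{A'}\leq\kappa_A$. The finite subalgebras form a directed set, so the $\kappa_A$ converge. Let $[\sigma_0,\dots,\sigma_k]$ be the normalization of the limit.

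This labelled simplex is invariant under isometries. By Corollary \ref{Faces}, the construction commutes with faces and its tetrahedra are admissible. Let $\Phi$ be its composition with $\sd$. It sends a 3-simplex to a signed sum of 24 tetrahedra.

\paragraph{Step 2.} We choose a basepoint and use the hypothesis on $\mu\wedge\lambda$.

Extend $(p,q)$ to a basis of $\Z^2$. This gives generators $s=\mu^p\lambda^q$ and $g$ of $\langle\mu,\lambda\rangle$. Take $x$ and $\tau$ from Lemma \ref{Axis}, and put $x_j=g^jx$. After replacing $\mu$ or $\lambda$ by its inverse if necessary, we have $\mu\in g^a\langle s\rangle$ and $\lambda\in g^b\langle s\rangle$, where $a=|q|$ and $b=|p|$.

The homology of $\Gamma$ is that of the coinvariants $C_*(\Gamma)_\Gamma$, where $\pm\mu\wedge\lambda$ is represented by the cycle $(1,\mu,\mu\lambda)-(1,\lambda,\mu\lambda)$. So there are $m,N_0\geq1$ such that $m$ times this cycle is the boundary of a signed sum of at most $N_0$ simplices. We choose $m$ and $N_0$ to work for all four pairs $\mu^{\pm1},\lambda^{\pm1}$, so that they depend only on $\Gamma,\mu,\lambda$. Put
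$$\Theta=\Phi(x_0,x_a,x_{a+b})-\Phi(x_0,x_b,x_{a+b}).$$
Applying the orbit map $\gamma\mapsto\gamma x$ and then $\Phi$, we see that $m\Theta$ bounds $24N_0$ tetrahedra.

\paragraph{Step 3.} We show that $\Theta-T(a\ell,b\ell)$ bounds 44 tetrahedra, for some $\ell\in\Lambda(\tau)$.

By Proposition \ref{Periodic}, Lemma \ref{Closed} and the compactness of $\Lambda(\tau)$, it suffices to approximate the twelve triangles of $\Theta$ arbitrarily well by those of $\Phi_Q(z_{a,b})$, for periodic posets $Q$ of period $\tau$.

Let $I=[x_0,x_{a+b}]$. Choose a finite subalgebra $A$ containing $x_0,\dots,x_{a+b}$, for which the twelve functions $\kappa_A$ are close to their limits. All halfspaces involved separate $x_0$ from $x_{a+b}$. So by Lemma \ref{Trace}(3) we may replace $A$ by $A\cap I$. Let $B$ be the subalgebra generated by $\bigcup_i g^iA$. It lies in the increasing union of the intervals $I_j=[x_{-j},x_j]$.

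The gate map to $I_j$ sends $B$ onto $B\cap I_j$. It sends $g^iA\subset[x_i,x_{i+a+b}]$ to an endpoint of $I_j$ for all but finitely many $i$. Hence $B\cap I_j$ is finitely generated, and so finite. Thus $B$ is discrete.

Let $Q$ be the weighted poset of halfspaces of $B$, and let $F_j$ consist of those containing $x_j$. The $x_j$ lie in order on a geodesic, and $B$ lies in their convex hull. So each halfspace meets the sequence $(x_j)$ in a proper nonempty final or initial segment. This divides $Q$ into $Q^+$ and $Q^-$, with no comparabilities between them. Each part has width at most $r$, by Lemma \ref{Trace}(1) applied to $x_{\pm j}$ for large $j$. The sets $F_1\setminus F_0$ and $F_0\setminus F_1$ are finite, of weight $d(x_0,x_1)=\tau$. So $Q$ is periodic of period $\tau$.

By Lemma \ref{Trace}(3), the triangles of $\Phi_Q(z_{a,b})$ are the normalizations of the functions $\kappa_{B\cap I}$. Since $A\subset B\cap I$, these functions lie between the $\kappa_A$ and their limits. This is the required approximation.

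\paragraph{Step 4.} By Steps 2 and 3, $mT(a\ell,b\ell)$ bounds $N=24N_0+44m$ tetrahedra, and $\ell\neq0$. Proposition \ref{Height} gives $\max(a,b)\leq4^{27Nr^3}$.
\end{proof}

\section{Dehn filling and metrization}\label{Applications}

\subsection{Cubical dimension}

Let $M$ be a compact orientable 3-manifold whose boundary is a torus, and let $\mu,\lambda$ be a basis of $\pi_1\partial M$. The torus bounds in $M$, so $\mu\wedge\lambda=0$ in $H_2(\pi_1M;\Q)$. An action of $\pi_1M(p/q)$ is an action of $\pi_1M$ in which $\mu^p\lambda^q$ acts trivially. The image of $\langle\mu,\lambda\rangle$ is generated by the core of the filling. So Theorem \ref{Slopes} gives the following.

\begin{cor}\label{Core}
There is $C=C(M,\mu,\lambda)$ such that, if $\max(|p|,|q|)>e^{Cr^3}$, then the core of $M(p/q)$ fixes a point in every action of $\pi_1M(p/q)$ on a complete connected median space of rank at most $r$. \qed
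\end{cor}

\begin{thm}\label{Filling}
Suppose that the interior of $M$ is hyperbolic of finite volume. There is $c>0$ such that, if $M(p/q)$ is hyperbolic and its fundamental group acts freely on a CAT(0) cube complex of dimension $r$ or on a complete connected median space of rank $r$, then $r\geq c(\log\max(|p|,|q|))^{1/3}$.
\end{thm}

\begin{proof}
By Thurston's Dehn filling theorem \cite{Th}, for all but finitely many slopes the filling is hyperbolic and its core is a closed geodesic. The core is then a nontrivial element, so it fixes no point, and Corollary \ref{Core} gives the bound. Since $r\geq1$, the remaining slopes are covered by decreasing $c$.
\end{proof}

Next suppose only that $\partial M$ is incompressible. Call a properly immersed compact two-sided surface \emph{essential} if it is $\pi_1$-injective and no essential arc in it is homotopic into $\partial M$ relative to its endpoints. It has the \emph{$k$-plane property} if its elevations to the universal cover $\widetilde M$ are embedded, and among any $k$ of them some two are disjoint.

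\begin{cor}\label{Planes}
If an essential surface with the $k$-plane property has nonempty boundary, consisting of nonzero multiples of the slope $p/q$, then $\max(|p|,|q|)\leq e^{Ck^3}$.
\end{cor}

\begin{proof}
The elevations make $\widetilde M$ a space with walls. The dual CAT(0) cube complex \cite{Sa,CN} has dimension less than $k$, and the distance between the vertices determined by two points is the number of walls separating them. The walls meet a boundary plane in an infinite, doubly periodic, locally finite family of lines in the direction $p/q$. Since the surface is essential, each wall contains at most one of these lines. An orbit of $\mu^p\lambda^q$ in the plane lies in a strip meeting finitely many of the lines. So this element has bounded orbits in the cube complex, and it fixes a point. An orbit of $\langle\mu,\lambda\rangle$ contains pairs of points separated by arbitrarily many of the lines, so this group fixes no point. Apply Theorem \ref{Slopes}.
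\end{proof}

\subsection{Equivariant metrization}

\begin{thm}\label{NoMetric}
For every $r$ there is a closed hyperbolic 3-manifold $N$ whose universal cover has a $\pi_1N$-invariant, completely metrizable topological median algebra structure, but whose fundamental group has no free action on a complete connected median space of covering dimension at most $r$.
\end{thm}

\begin{proof}
Let $\phi$ be an orientation preserving pseudo-Anosov map of a closed surface $S$, and let $D$ be the Dehn twist about an essential simple closed curve $\gamma$. Then $D^k\phi$ is isotopic to a pseudo-Anosov map for all but finitely many $k$ \cite{Fa}. Its mapping torus $N_k$ is hyperbolic, by Thurston's hyperbolization theorem. The $N_k$ are Dehn fillings, along distinct slopes, of the complement of $\gamma$ in $N_0$. In each of them the peripheral subgroup contains the nontrivial class of $\gamma$. A median $j$-cube in a complete connected median space extends to an embedded copy of $[0,1]^j$ (see \cite[Section 4]{BBS}), so rank is at most covering dimension. The second assertion for $N=N_k$, with $k$ large, now follows from Corollary \ref{Core}.

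Let $T^s,T^u$ be the real trees dual to the invariant foliations of the monodromy. The natural map $\widetilde S\to T^s\times T^u$ is a bi-Lipschitz embedding for the singular flat metric, and its image is Guirardel's core \cite{Gu}. The core is the complement of a union of quadrants, that is, of products of halfspaces of the two trees. If the median of three points lies in a quadrant, then so does one of the points. So the core is a subalgebra, and $\widetilde N=\widetilde S\times\R$ inherits a complete median metric from the $\ell_1$ product $T^s\times T^u\times\R$. The group $\pi_1N$ acts on each factor by homotheties, so it preserves the median.
\end{proof}

\subsection{Several boundary tori}

Finiteness of slopes fails when there is more than one torus, even for actions on $\R$. Take a two-component link in $S^3$ with linking number 1. The homomorphism to $\Z$ which sends the meridians to coprime positive integers $a,b$ kills the slopes $-b/a$ and $-a/b$. These pairs of slopes lie on a curve, and a restriction of this kind holds in general.

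\begin{thm}
Let $M$ be a compact orientable 3-manifold whose boundary consists of $k\ge1$ tori, each with a fixed basis. For each $r$ there is a nonzero polynomial $f\in\Z[\zeta_1,\dots,\zeta_k]$ with the following property. Suppose that $\pi_1M$ acts on a complete connected median space of rank at most $r$, and that no peripheral subgroup fixes a point. If for each $j$ the slope $p_j/q_j\neq0,\infty$ on the $j$th torus fixes a point, then $f(p_1/q_1,\dots,p_k/q_k)=0$.
\end{thm}

\begin{proof}
The sum of the oriented tori bounds. Follow the proof of Theorem \ref{Slopes}, choosing a basepoint by Lemma \ref{Axis} for each torus. Changing the basepoint of a torus costs two prisms, hence at most $6\cdot24$ tetrahedra. We find signs $\eta_j$ and nonzero vectors $\ell^j$ such that $\sum_j\eta_jT(|q_j|\ell^j,|p_j|\ell^j)$ bounds $N$ tetrahedra, where $N$ depends only on $M$ and the bases.

As in Proposition \ref{Height}, form the linear system of the pattern, with unknowns $u^j,v^j$, and add the equations $v^j=\zeta_ju^j$. Equation \eqref{isotropic} becomes
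$$\sum_j\eta_j(\zeta'_j-\zeta_j)\langle u^j,u'^j\rangle=0$$
for solutions with parameters $\zeta$ and $\zeta'$. So along any line in the direction $(\eta_1,\dots,\eta_k)$, the spaces $S_\zeta\subset(\R^n_0)^k$ are pairwise orthogonal, and all but finitely many are zero. Hence a nonzero minor vanishes at $(|p_j/q_j|)_j$. Let $f$ be the product of all nonzero minors, over the finitely many patterns and all sign changes of the variables.
\end{proof}

We do not know the true growth rate in Theorem \ref{Filling}. The theorem also leaves open whether the dimension can be bounded after passing to finite covers.

\end{document}
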